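\documentclass{amsart}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bnabla}{\boldsymbol\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tw}{tw}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[An integral formula and unitarity of the Hitchin connection]{An integral formula and the invariant unitarity of the Hitchin connection}
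\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short geometric proof that the Hitchin connection for $SU(2)$ projectively preserves a mapping class group invariant Hermitian structure, in every genus $g>1$ and at every level. The proof rests on an explicit convergent integral over the Jacobian and a power of the curve. We also show that exactly one such projective structure makes the boundary basis of every pair of pants decomposition orthogonal.
\end{abstract}
\maketitle

\section{Introduction}

Fix a closed oriented surface $\Sigma$ of genus $g>1$ with a marked point $p$. Write $\cT$ and $\Gamma$ for the Teichm\"uller space and the mapping class group of $(\Sigma,p)$. Let $M$ be the moduli space of flat $SU(2)$-connections on $\Sigma-\{p\}$ whose holonomy around $p$ is $-\mathrm{Id}$. A point $\sigma\in\cT$ identifies $M$ with the moduli space $M_\sigma$ of stable rank two bundles of determinant $\cO(p)$. If $\cL$ is the ample generator of $\Pic(M_\sigma)$ and $k\geq1$, the spaces
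\[
H^{(k)}_\sigma=H^0(M_\sigma,\cL^k)
\]
form a holomorphic vector bundle $H^{(k)}$ over $\cT$.

\begin{thm}[Axelrod, Della Pietra and Witten \cite{ADW}; Hitchin \cite{H}]
There is a projectively flat, $\Gamma$-invariant connection $\bnabla$ in $H^{(k)}$, given locally over $\cT$ by holomorphic heat operators on $\cL^k$.
\end{thm}

\begin{defn}
A \emph{projective Hermitian structure} is a positive definite Hermitian structure, taken up to multiplication by a positive function on $\cT$. It is \emph{projectively preserved} by $\bnabla$ if
\[
d(s,s')-(\bnabla s,s')-(s,\bnabla s')=\alpha\,(s,s')
\]
for a one-form $\alpha$ independent of the sections $s,s'$.
\end{defn}

We next describe the boundary behaviour of $\bnabla$. Put
\[
\ell=2k,\qquad \kappa=\ell+2,\qquad \mu_a=\frac{a(a+2)}{4\kappa}.
\]
A triple $(a,b,c)$ in $\{0,\dots,\ell\}$ is \emph{admissible} if it satisfies the triangle inequalities and its sum is even and at most $2\ell$. Let $P$ be a pair of pants decomposition of $\Sigma$ by curves which avoid $p$. A labelling $l:P\to\{0,\dots,\ell\}$ is admissible if the triple $(a,b,c)$ around each pair of pants is admissible, where for the pair of pants containing $p$ we use $(\ell-a,b,c)$ instead.

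The bundle $H^{(k)}$ is a bundle of conformal blocks (Section~\ref{s:conn}). By Tsuchiya, Ueno and Yamada \cite{TUY}, it therefore extends to the nodal curve obtained by pinching $P$. The fibre there is a sum of lines $\bigoplus_l\cV_{P,l}$, one for each admissible labelling. In terms of plumbing parameters $q_\gamma$, sewing turns $\psi\in\cV_{P,l}$ into a covariant constant section
\[
\prod_{\gamma\in P}q_\gamma^{\mu_{l(\gamma)}}\,\bigl(\psi+O(q)\bigr).
\]
Sending the value of this section at $\sigma_0\in\cT$ to $\psi$ defines, up to a scalar, an isomorphism
\[
P_\infty(\sigma_0,P):H^{(k)}_{\sigma_0}\longrightarrow\bigoplus_l\cV_{P,l}.
\]
It is the limit of parallel transport towards $P$, with each line rescaled at its own rate.

\begin{thm}\label{t:main}
The bundle $H^{(k)}$ has exactly one projective Hermitian structure with the following two properties.
\begin{enumerate}
\item It is projectively preserved by the Hitchin connection.
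\item For all $\sigma_0$ and $P$, the map $P_\infty(\sigma_0,P)$ is a projective isometry onto an orthogonal sum of Hermitian lines $\cV_{P,l}$.
\end{enumerate}
This structure is invariant under $\Gamma$.
\end{thm}

This is the main theorem of Andersen \cite[Theorem 1.10]{A}, with its boundary condition corrected. In \cite{A}, the map $P_\infty$ is an unrescaled limit, and its target is the space of covariant constant sections over the Bohr--Sommerfeld leaves of $P$, with the pointwise norm. \emph{We do not prove that version.} Section~\ref{s:BS} shows that it is false as printed, and that even with the right set of leaves no map has the properties used in \cite{A}. For this reason we use the lines at the nodal curve. Their norms are not prescribed in Theorem~\ref{t:main}: orthogonality alone determines them up to a common factor. The large $k$ comparison with the $L^2$ structure \cite[Theorem 1.11]{A} is a separate statement, which we do not treat.

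The heart of the paper is the following result. It uses no degeneration, and applies in particular to $H^{(k)}$.

\begin{thm}\label{t:int}
On every bundle of $\mathfrak{sl}_2$ conformal blocks in genus $g>1$, the integral \eqref{e:form} below converges. It defines a projective Hermitian structure which is projectively preserved by the connection and invariant under the mapping class group.
\end{thm}

We restrict a section $s$ to extensions of line bundles and multiply it by one Riemann theta function. The result is a holomorphic top form $\Phi(s)$ on a configuration space of the curve, with values in a flat unitary bundle of abelian theta functions. If $s$ is covariant constant, then the variation of $\Phi(s)$ is a divergence, so $\int|\Phi(s)|^2$ is constant.

The established route to unitarity in higher genus passes from the Hitchin connection to conformal blocks \cite{La}, identifies these with the Reshetikhin--Turaev theory through the series of papers of Andersen and Ueno ending with \cite{AU2}, and then uses the positivity of the skein theoretic form \cite{BHMV}. The argument in \cite{A} also relies on this identification. We use neither it nor any unitarity result in genus zero.

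The closest earlier work is that of Gaw\k{e}dzki and Ramadas. Using Bertram's description of sections by extensions \cite{Ber}, Gaw\k{e}dzki \cite{Ga} derived a different integral from a formal path integral, and left its convergence and flatness open. The torus with one point is treated in \cite{FG}. Ramadas \cite{R} proved unitarity in genus zero by mapping conformal blocks to square integrable holomorphic forms, and Looijenga \cite{Lo1} and Belkale \cite{Be} developed his method. We follow this strategy; see \cite{Lo2} for a different approach to higher genus. Our Lemma~\ref{l:ward} is a geometric form of the exactness of the stress tensor in the twisted $N=2$ coset model of Kazama and Suzuki \cite{KaS}. The use of a point labelled $1$ in Sections~\ref{s:orth} and~\ref{s:uniq} follows Koberda and Santharoubane \cite{KoS}, and the uniqueness argument is modelled on their irreducibility proof and that of Roberts \cite{Ro}.

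\section{The Hitchin connection}\label{s:conn}

In this section we recall how the connection is expressed by regluing operators.

Let $E$ be a bundle of rank $r$ on a curve $C$, and put $\cD(E)=\det H^0(E)^*\otimes\det H^1(E)$. A coordinate $t$ and a frame of $E$ at $x\in C$ realize $W=H^0(C-x,E)$ as a subspace of
\[
\bC((t))^r=H_-\oplus H_+,\qquad H_-=t^{-1}\bC[t^{-1}]^r,\qquad H_+=\bC[[t]]^r .
\]
Let $U$ be one of the operators $X_m=Xt^m$, with $X\in\mathfrak{gl}_r$, or $T_m=-t^{m+1}\partial_t$. Moving $W$ to $e^{-\eps U}W$ reglues the bundle or the curve at $x$, and leaves all data over $C-x$ fixed. These vector fields lift to $\cD(E)$, and so act on its local sections. The lifts have the following standard properties \cite{ADKP,BS,SW}.
\begin{enumerate}
\item[(R1)] They are compatible with exact sequences of bundles, and operators at different points commute. A section is independent of the frame exactly when all $X_m$ with $m\geq0$ kill it. Moreover
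\begin{align*}
[X_m,X'_{m'}]&=[X,X']_{m+m'}+m\,\delta_{m+m',0}\tr(XX'),\\
[T_m,X_{m'}]&=-m'X_{m+m'}+\tfrac12m(m+1)\,\delta_{m+m',0}\tr X .
\end{align*}
\item[(R2)] If $\chi(E)=0$, then $\cD(E)$ has a canonical section $\theta$. Where $\theta\neq0$, the space $W$ is the graph of a map $A:H_-\to H_+$. If $U$ has index $m<0$ and $e^{-\eps U}=\left(\begin{smallmatrix}a&b\\0&*\end{smallmatrix}\right)$, then $e^{\eps U}\theta=\det(1+a^{-1}bA)\,\theta$ as power series in $\eps$.
\end{enumerate}

Now fix any level $\ell\geq1$, put $\kappa=\ell+2$, and let $p_1,\dots,p_n\in C$ be distinct points with weights $\lambda_j\in\{0,\dots,\ell\}$. Until the end of Section~\ref{s:int}, $\cT$ is the Teichm\"uller space of such pointed curves. Let $\cV$ be the bundle over $\cT$ whose fibre is the space of sections of
\[
\cD(E)^\ell\otimes\bigotimes_j(E_{p_j}/F_j)^{\lambda_j}
\]
over the smooth connected stack of $SL_2$-bundles $E$ with lines $F_j\subset E_{p_j}$.

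By \cite{BL,Pa,LS}, $\cV$ is the bundle of conformal blocks of \cite{TUY}. As part of this identification, regluing at any point generates from a section $s$ an integrable highest weight module of level $\ell$. Its highest weight is $0$ at an unmarked point, and $\lambda_j$ at $p_j$, where we use frames whose first vector spans $F_j$.

Regluing by $T_{-2}$ at an unmarked point $x$ gives a tangent vector $V$ to $\cT$, the Schiffer variation at $x$. These vectors span the holomorphic tangent space. Let $e,h,f$ be the standard basis of $\mathfrak{sl}_2$. Up to a scalar multiple of $s$, the derivative of a holomorphic section $s$ along $V$ for the connection of \cite{TUY} is given by the Sugawara formula
\begin{equation}\label{e:sug}
\dot s=Bs-\frac1\kappa f_{-1}e_{-1}s,\qquad B=T_{-2}-\frac1{4\kappa}h_{-1}^2-\frac1{2\kappa}h_{-2}.
\end{equation}

Suppose that $n=1$ and $\lambda_1=\ell=2k$. The Hecke modification $E'\supset E$ along $F_1$ has determinant $\cO(p)$, and $\cD(E')=\cD(E)\otimes E_p/F_1$. This identifies $\cV$ with $H^{(k)}$, up to a line bundle on $\cT$ \cite[\S9]{BL}. The next lemma is Laszlo's theorem \cite{La} in odd degree.

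\begin{lem}
Under this identification, \eqref{e:sug} agrees projectively with the Hitchin connection.
\end{lem}

\begin{proof}
The operator \eqref{e:sug} is $T_{-2}$ minus the corresponding Sugawara operator, and this difference commutes with $\mathfrak{sl}_2((t))$. It therefore preserves independence of the frame, and defines a holomorphic heat operator on $\cL^k$ over $V$. Its symbol, like that of Hitchin's operator, is a constant multiple of the function $\phi\mapsto\tr\phi(x)^2$ on $T^*M_\sigma$. If the two constants were different, a combination of the two operators would be a first order operator lifting $V$. The Kodaira--Spencer class of $M_\sigma$ along $V$ would then vanish, contrary to \cite{NR}. So the difference of the operators has order at most one. It is a scalar, since $M_\sigma$ has no nonzero holomorphic vector field \cite{NR}.
\end{proof}

\section{Construction of the Hermitian structure}

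Adding a point of weight zero pulls back $\cV$ and its connection, and a projectively preserved, invariant structure on the pull-back descends. We may therefore assume that $n\geq 1$ and that $g-1+n=2d$ is even. Put
\[
D=p_1+\dots+p_n,\qquad J=\Pic^d(C),\qquad N=\ell d-\tfrac12\sum_j\lambda_j .
\]
For $L\in J$, the bundle $L^2(-D)$ has degree $g-1$. From now on, $\theta$ denotes the canonical section of $\cD(L^2(-D))$.

A class $\xi\in H^1(L^{-2})$ defines an extension $0\to L^{-1}\to E_\xi\to L\to0$, and we take $F_j=L^{-1}_{p_j}$. A section $s\in\cV_\sigma$ becomes a holomorphic function of $\xi$ with values in the line $\cD(L^{-1}\oplus L)^\ell\otimes\bigotimes_jL_{p_j}^{\lambda_j}$. Scaling $L$ by $c$ multiplies $\xi$ by $c^{-2}$ and acts on this line by $c^{-2N}$. Hence $s(E_\xi)$ is a homogeneous polynomial in $\xi$ of degree $N$.

These polynomials determine $s$. Indeed, the obstruction to following a first order deformation of $(E_\xi,F_j)$ by a deformation of the subbundle lies in $H^1(L^2(-D))$, which vanishes where $\theta\ne0$. So the extensions cover an open subset of the stack. In particular $N$ is a non-negative integer, unless $\cV=0$.

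Let $K$ be the canonical bundle of $C$. By Serre duality, the polynomial is a symmetric section $\Psi(z_1,\dots,z_N)$ of $(KL^2)^{\boxtimes N}$ over $C^N$. Choose a coordinate $t_i$ and a frame of $L$ at each $z_i$, and mark the regluing operators there with a superscript $(i)$. Since $e^{(i)}_{-1}$ translates $\xi$ by evaluation at $z_i$, we can normalize $\Psi$ so that
\begin{equation}\label{e:psi}
\Psi=e^{(1)}_{-1}\cdots e^{(N)}_{-1}s\qquad\text{at }E=L^{-1}\oplus L .
\end{equation}

\begin{lem}\label{l:van}
Let $y\in C$ have weight $\lambda$, where $\lambda=0$ if $y$ is unmarked. As a function of any $m$ of its variables, $\Psi$ vanishes at $(y,\dots,y)$ to order at least
\[
o(m)=m(m+\lambda-\ell)/\ell .
\]
\end{lem}

\begin{proof}
The Taylor coefficient with exponents $a_1,\dots,a_m$ is obtained from the vector $e_{-a_1-1}\cdots e_{-a_m-1}s$ of the integrable module at $y$. This vector has weight $\lambda+2m$ and depth $m+\sum a_i$. By \cite[Proposition 11.4(a)]{Kac}, it is zero unless $4\ell\,(m+\sum a_i)\geq(\lambda+2m)^2-\lambda^2$, that is, unless $\sum a_i\ge o(m)$.
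\end{proof}

Let $Y\to\cT$ be the family with fibre $C^N$. On the family with fibre $J\times C^N$, consider the line bundle
\[
\cA=\cD(L^{-1}\oplus L)^\ell\otimes\cD(L^2(-D))\otimes\bigotimes_jL^{\lambda_j}_{p_j}\otimes\bigotimes_iL^2_{z_i}.
\]
It is well defined because scalings of $L$ act trivially on it. Let $\cH$ be its direct image on $Y$, with fibres $H^0(J,\cA)$. Then
\[
\Phi(s)=\theta\,\Psi
\]
is a holomorphic $N$-form on $C^N$ with values in $\cH$, and it is nonzero if $s\neq0$.

To put a metric on $\cH$, we introduce the divisors and the line bundle
\begin{gather*}
\Delta=2\sum_{i<i'}\{z_i=z_{i'}\}+\sum_{i,j}(\lambda_j+2)\{z_i=p_j\}\subset Y,\\
Q=K+2\sum_iz_i+\sum_j(\lambda_j+2)p_j,\qquad \eta=L^{2\kappa}(-Q).
\end{gather*}
The degree of $\eta$ is zero. We use Deligne's bimultiplicative pairing \cite{D}, written additively and modulo line bundles from $\cT$. For line bundles $F$ it satisfies $2\cD(F)=-\langle F,F-K\rangle$ and $\langle F,z\rangle=F_z$, and adjunction reads $\langle z,z+K\rangle=0$. These formulae give
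\[
2\cA=-2\kappa\langle L,L\rangle+2\langle L,Q\rangle,\qquad\langle Q,Q\rangle=4\Delta .
\]
Completing the square, we get $4\kappa\cA=-\langle\eta,\eta\rangle+4\Delta$. Thus, locally over $\cT$,
\begin{equation}\label{e:iso}
\cA^{4\kappa}\cong\eta^*\cO(2\Theta)\otimes\cO(4\Delta),
\end{equation}
where $\Theta\subset\Pic^0(C)$ is a symmetric theta divisor.

Give $\cO(\Theta)$ its standard metric, whose curvature is translation invariant, and give the canonical section of $\cO(\Delta)$ length one. Away from $\Delta$, this defines a metric on $\cA$. Integrating over $J$ against Haar measure, we get a metric $\langle\cdot,\cdot\rangle_\cH$ on $\cH$. We define
\begin{equation}\label{e:form}
(s,s')=i^{N^2}\int_{C^N}\langle\Phi(s),\Phi(s')\rangle_\cH .
\end{equation}
For a fixed pointed curve, the isomorphism \eqref{e:iso} and the metric on $\cO(2\Theta)$ are unique up to constants. So once we know that it converges, \eqref{e:form} is a mapping class group invariant projective Hermitian structure.

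\begin{lem}\label{l:flat}
After rescaling by a function on $\cT$, the metric on $\cH$ is flat over $Y-\Delta$. Its connection $\nabla$ is induced by holomorphic differential operators on $\cA$. Along vector fields tangent to $\Delta$, these operators extend holomorphically across $\Delta$.
\end{lem}

\begin{proof}
Locally over $Y$, identify $J$ with $\bC^g/(\bZ^g+\tau\bZ^g)$ in such a way that $L\mapsto\eta$ is multiplication by $2\kappa$. Let $\delta$ be a local equation for $\Delta$. By \eqref{e:iso}, $\cA$ is then $\cO(2\kappa\Theta)$ twisted by a line bundle of finite order, and its squared norm is $|\delta|^{-2/\kappa}$ times the standard one. So $\cH$ has a frame $\vartheta_\alpha$ of classical theta functions of order $2\kappa$ with fixed rational characteristics. In the standard metric these are orthogonal, with a common norm which depends only on $\tau$. After rescaling, $\delta^{1/\kappa}\vartheta_\alpha$ is therefore a local holomorphic orthonormal frame away from $\Delta$. The $\vartheta_\alpha$ satisfy the classical heat equation, so $\nabla$ is the classical heat operator minus $\kappa^{-1}d\log\delta$.
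\end{proof}

\section{The variation of the holomorphic form}

In this section we show that the variation of $\Phi$ is a divergence. Let $s$ be a local holomorphic section of $\cV$, and write $\Phi=\Phi(s)$. Choose $x$ and $t$ holomorphically over a small open set of $\cT$, so that $V$ is a holomorphic vector field. The operator $T_{-2}$ fixes the points $z_i,p_j\in C-x$. It thus defines a lift $v$ of $V$ to $Y$, which is holomorphic and tangent to $\Delta$ away from the loci $z_i=x$.

Where $\theta\neq0$, let $S$ be the unique section of $L^2(-D+x)$ with expansion
\[
S=t^{-1}+S_0+S_1t+\cdots
\]
at $x$. Let $\Psi_i$ be $\Psi$ with $z_i$ replaced by $x$, and put
\[
\Phi_i=\theta\,S(z_i)\,\Psi_i,\qquad B_i=\partial_i-\frac1\kappa h^{(i)}_{-1}.
\]
Here all quantities are written in the chosen coordinates and frames, and $\partial_i$ is the derivative in $z_i$. By Cramer's rule, $\theta S$ is holomorphic in $L$ across $\theta=0$. Hence $\Phi_i$ is a section of $\cH$, holomorphic except for a simple pole along $z_i=x$.

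\begin{lem}\label{l:ward}
We have $\Phi(\dot s)=B\Phi+\sum_iB_i\Phi_i$.
\end{lem}

\begin{proof}
We may assume that $\theta\ne0$ and that the points $x,z_i,p_j$ are distinct. The operators $B$ and $B_i$ are tangent to the locus of split bundles, so only the last term of \eqref{e:sug} has to be rewritten.

The endomorphism $Sf$ of $L^{-1}\oplus L$ is regular on $C-x$ and vanishes at the $p_j$. Regluing by its expansions at $x,z_1,\dots,z_N$ simultaneously does not move the framed bundle. At this bundle it therefore acts by a scalar, which is zero because $Sf=\frac12[Sf,h]$ is a commutator of two such operators. We apply this operator to $e_{-1}\prod_ie^{(i)}_{-1}s$. At each point we have $f_0e_{-1}s=-h_{-1}s$, $f_1e_{-1}s=\ell s$, and $f_me_{-1}s=0$ for $m\geq2$. The result is
\[
f_{-1}e_{-1}\prod_ie^{(i)}_{-1}s=(S_0h_{-1}-\ell S_1)\Psi+\sum_i\bigl(S(z_i)h^{(i)}_{-1}-\ell S'(z_i)\bigr)\Psi_i .
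\]
By \eqref{e:sug} and \eqref{e:psi}, it now suffices to prove
\begin{align}
B(\theta\Psi)&=\theta B\Psi-\frac\theta\kappa\,(S_0h_{-1}-\ell S_1)\Psi,\label{e:one}\\
B_i\Phi_i&=-\frac\theta\kappa\,\bigl(S(z_i)h^{(i)}_{-1}-\ell S'(z_i)\bigr)\Psi_i .\label{e:two}
\end{align}

Let $j_m$ denote regluing of $L^2(-D)$ by $t^m$, so that $h_m=-2j_m$ on this bundle. Let $t^{-2}+R_0+O(t)$ be the element of its space $W$ with polar part $t^{-2}$. Expanding the determinant in (R2) gives
\[
j_{-1}\theta=-S_0\theta,\qquad j_{-1}^2\theta=(S_1-R_0)\theta,\qquad j_{-2}\theta=-(S_1+R_0)\theta,\qquad T_{-2}\theta=S_1\theta .
\]
Hence $h_{-1}\theta=2S_0\theta$ and $B\theta=(\ell/\kappa)S_1\theta$, and the Leibniz rule gives \eqref{e:one}.

Let $S^{(i)}=t_i^{-1}+S_0^{(i)}+\cdots$ be the analogue of $S$ with its pole at $z_i$. To first order, regluing by $j^{(i)}_{-1}$ replaces the expansion of $S$ at $z_i$ by $(1-\eps/t_i)(S+\eps S(z_i)S^{(i)})$. Thus $j^{(i)}_{-1}S(z_i)=S_0^{(i)}S(z_i)-S'(z_i)$. Since $j^{(i)}_{-1}\theta=-S^{(i)}_0\theta$, we get $h^{(i)}_{-1}(\theta S(z_i))=2\theta S'(z_i)$. This gives \eqref{e:two}, because $\theta$ and $\Psi_i$ do not depend on $z_i$.
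\end{proof}

\begin{lem}\label{l:ab}
On sections of $\cH$ we have $B_i=\nabla_{\partial_i}$ and $B=\nabla_v+\beta$, where $\beta$ is a function on $\cT$.
\end{lem}

\begin{proof}
We first check that $B$ and $B_i$ do not depend on the frames. On the determinant factors of $\cA$, (R1) gives
\[
[h_m,h_{-m}]=2\kappa m,\qquad[h_1,T_{-2}]=h_{-1},\qquad[h_2,T_{-2}]=2h_0+2 .
\]
If $\phi$ is a local section of $\cA$, it follows that $h_1B\phi=(h_{-1}-h_{-1})\phi=0$ and $h_2B\phi=(2-2)\phi=0$. The other $h_m$ with $m\geq0$ clearly kill $B\phi$. At $z_i$, the components of sections of $\cA$ are characterized by $h^{(i)}_0\phi=2\phi$ and $h^{(i)}_m\phi=0$ for $m>0$. Since $\partial_i=T^{(i)}_{-1}$, we have $h^{(i)}_1B_i\phi=(h^{(i)}_0-2)\phi=0$, and the other conditions on $B_i\phi$ are again clear.

Thus $\beta=B-\nabla_v$ and $\beta_i=B_i-\nabla_{\partial_i}$ are global holomorphic differential operators along $J$, of order at most two. On an ample line bundle over an abelian variety, every such operator is a scalar \cite{W}. By Lemma~\ref{l:flat}, $\beta$ is then a holomorphic function on $(C-x)^N$, and $\beta_i$ is holomorphic away from $\Delta$.

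Fix general $z_2,\dots,z_N$ and let $z_1$ approach $x$. Put $w=t(z_1)$, and use the coordinate and frame near $x$ also at $z_1$. Regluing at $x$ changes this frame and this coordinate, so that
\[
h_m=h'_m-2w^m,\qquad T_{-2}=T'_{-2}-w^{-1}\partial_1 .
\]
The primed operators act, with $w$ held fixed, on the factors of $\cA$ other than $L^2_{z_1}$. They are regular at $w=0$. When we substitute in $B$, the double poles cancel and we get
\[
B=B'-w^{-1}\bigl(\partial_1-\kappa^{-1}h'_{-1}\bigr).
\]
At $w=0$ we have $h^{(1)}_{-1}=h'_{-1}$, so $B+w^{-1}B_1$ is regular there. The vector field $v+w^{-1}\partial_1$ is regular as well, and hence so is $\beta+w^{-1}\beta_1$.

As a function of $z_1\in C$, then, $\beta$ has at most one simple pole. Since $g>0$, it is constant, and so $\beta_1$ vanishes at $z_1=x$. But $\beta_1$ does not involve $x$, and $x$ and $t$ were arbitrary. Hence $\beta_1=0$. The same argument applies to every $z_i$.
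\end{proof}

Let $\Xi$ be a vector field on $Y$ with coefficients in $\cH$-valued relative $N$-forms, of the form $\Phi V+\sum\Xi_i\partial_i$ in local coordinates $(\sigma,z)$. Its divergence $\Div\Xi=\nabla_V\Phi+\sum\nabla_{\partial_i}\Xi_i$ is independent of the choice of fibre coordinates.

\begin{prop}\label{p:div}
The field $\Xi=\Phi\,v+\sum_i\Phi_i\,\partial_i$ is holomorphic along all of $C^N$ and tangent to $\Delta$. It satisfies
\[
\Div\Xi=\Phi(\dot s-\beta s).
\]
\end{prop}

\begin{proof}
Near $z_i=x$, the polar part of $v$ is $-t(z_i)^{-1}\partial_i$ and that of $\Phi_i$ is $t(z_i)^{-1}\Phi$, so the poles cancel. The field $v$ is tangent to $\Delta$. So is $\sum\Phi_i\partial_i$, because $\Phi_i=\Phi_{i'}$ along $z_i=z_{i'}$ and $\Phi_i=0$ along $z_i=p_j$. The formula for the divergence is Lemma~\ref{l:ward} combined with Lemma~\ref{l:ab}.
\end{proof}

\section{Convergence and flatness of the Hermitian structure}\label{s:int}

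In this section we prove Theorem~\ref{t:int}. Let $s'$ be a second holomorphic section of $\cV$, and put $\Phi'=\Phi(s')$. We take components in the frame $\vartheta_\alpha$ of Lemma~\ref{l:flat}. Note that $\Xi(\log\delta)$ is holomorphic by Proposition~\ref{p:div}, and that the components of $\Phi$ are among those of $\Xi$.

\begin{lem}\label{l:conv}
Let $G$ be a component of $\Xi$ or of $\Xi(\log\delta)$, and let $G'$ be a component of $\Phi'$. Locally on $Y$, the function $|GG'|\,|\delta|^{-2/\kappa}$ is bounded by an integrable function of $z$ which is independent of $\sigma$.
\end{lem}

\begin{proof}
In suitable local coordinates, the support of $\Delta$ is a product of braid arrangements, independent of $\sigma$. Consider the submanifolds $\Lambda$ on which
\begin{enumerate}
\item[(a)] $m\geq1$ of the variables equal one marked point, of weight $\lambda$, or
\item[(b)] $m\geq2$ of the variables are equal; in this case put $\lambda=0$.
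\end{enumerate}
Blowing these up in order of increasing dimension turns $\Delta$ into a divisor with normal crossings \cite{DP}. It is therefore enough to show that, at a general point of each $\Lambda$,
\begin{equation}\label{e:crit}
\operatorname{ord}_\Lambda(GG')>2\bigl(\kappa^{-1}\operatorname{ord}_\Lambda\delta-\operatorname{codim}\Lambda\bigr).
\end{equation}

Put $u=m+\lambda-\ell-1$. In case (a), $\delta$ has order $m(m+\lambda+1)$ and the right side of \eqref{e:crit} is $2mu/\kappa$. In case (b), $\delta$ has order $m(m-1)$ and the right side is $2(m-1)(u-1)/\kappa$. If $u<0$ there is nothing to prove, so assume $u\geq0$. Then $o(m)\geq o(m-1)$, and
\[
o(m)+o(m-1)=(2mu+\ell+1-\lambda)/\ell .
\]

We now use Lemma~\ref{l:van}. The forms $\Phi$ and $\Phi'$ have order at least $o(m)$, and so does $\Phi_i$ if $z_i$ is not one of the $m$ variables. For such $i$, the function $\partial_i\log\delta$ is regular at a general point of $\Lambda$, as is $v(\log\delta)$. For the remaining $i$, the order of $\Psi_i$ is at least $o(m-1)$ and that of $\partial_i\log\delta$ is at least $-1$. In case (a), the factor $S(z_i)$ adds one to the order. So $G$ has order at least $o(m-1)$ in case (a), and at least $o(m-1)-1$ in case (b). In both cases $GG'$ has order at least $(2mu+1)/\ell$, which gives \eqref{e:crit}.
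\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:int}]
By Lemma~\ref{l:conv}, the integral \eqref{e:form} converges and is continuous in $\sigma$. Positivity and invariance were noted after \eqref{e:form}.

Let $\rho$ be the length of the canonical section of $\cO(\Delta)$ in some smooth metric. Put $\chi_\eps=\chi(\eps\log\rho)$, where $\chi$ is smooth, equals $0$ on $(-\infty,-2]$, and equals $1$ on $[-1,\infty)$. The form $\Phi'$ is holomorphic, the connection $\nabla$ is unitary, and $\chi_\eps$ vanishes near $\Delta$. Integration by parts along the fibre therefore gives
\[
V\int_{C^N}\chi_\eps\langle\Phi,\Phi'\rangle_\cH=\int_{C^N}\chi_\eps\langle\Div\Xi,\Phi'\rangle_\cH+\int_{C^N}\langle\Xi(\chi_\eps),\Phi'\rangle_\cH .
\]
By Lemma~\ref{l:conv}, the last term is $O(\eps)$ and the other two integrals converge as $\eps\to0$, locally uniformly in $\sigma$. By Proposition~\ref{p:div}, we obtain
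\[
V(s,s')=(\dot s,s')-\beta\,(s,s')
\]
in the sense of distributions. The fields $V$ span the holomorphic tangent bundle of $\cT$, and conjugation gives the antiholomorphic derivatives. These equations show that the structure is smooth and projectively preserved.
\end{proof}

\section{Orthogonality at the boundary}\label{s:orth}

For a surface with labelled points, write $Z$ for the space of covariant constant conformal blocks. It carries a projective action of the mapping class group. We use the factorization theorem of \cite{TUY} in the following form; see also \cite{BK,AU1}.
\begin{enumerate}
\item[(F1)] Cutting along disjoint curves decomposes $Z$ as a direct sum, over labellings of the curves, of the tensor products of the spaces of the pieces. This is compatible with further cutting and, projectively, with diffeomorphisms. A hole labelled $0$ can be filled in. For a pair of pants decomposition, the summands are those given by $P_\infty$.
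\item[(F2)] The space of a pair of pants is a line if its labels are admissible, and is zero otherwise.
\item[(F3)] Up to a common scalar, the Dehn twist $\tw_\gamma$ acts by $e^{2\pi i\mu_a}$ on the summand where $\gamma$ has label $a$. For a sphere with holes, the action is linear and there is no such scalar.
\end{enumerate}

We return to $\ell=2k$, and let $Z$ be the space of $(\Sigma,p)$ with $p$ labelled $\ell$. A projective Hermitian structure on $H^{(k)}$ which is projectively preserved is the same as an inner product on $Z$ up to scale.

Add two points $p',p''$ labelled $1$, inside a small disc $\mathbb D$, and let $\tilde Z$ be the resulting space. By (F1) and (F2), $Z$ is the summand of $\tilde Z$ in which $\partial\mathbb D$ has label $0$.

\begin{proof}[Proof of existence and invariance in Theorem~\ref{t:main}]
Place $\mathbb D$ next to $p$. Theorem~\ref{t:int} gives a projectively invariant inner product on $\tilde Z$, and we restrict it to $Z$. Every element of $\Gamma$ has a representative which fixes a disc containing $p$ and $\mathbb D$, so the restriction is projectively $\Gamma$-invariant.

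It remains to show that, for each essential simple closed curve $\gamma$ missing that disc, the decomposition of $\tilde Z$ along $\gamma$ is orthogonal. Choose $\gamma'$ so that $\gamma$ and $\gamma'$ bound an annulus whose only marked point is $p'$. By (F2), the labels of $(\gamma,\gamma')$ have the form $(a,a\pm1)$. Up to a common scalar, $\tw_{\gamma'}\tw_\gamma^{-1}$ acts on the corresponding summand by
\[
e^{2\pi i(\mu_{a\pm1}-\mu_a)}=e^{\pi i/2\kappa}\,e^{\pm\pi i(a+1)/\kappa}.
\]
Since $0<a+1<\kappa$, this eigenvalue determines $a$. A multiple of a unitary operator has orthogonal eigenspaces, so summands with different $a$ are orthogonal.
\end{proof}

\section{The four punctured sphere and uniqueness}\label{s:uniq}

Two inner products on $Z$ which satisfy Theorem~\ref{t:main} differ by an operator $A$ which is diagonal for every pair of pants decomposition. In particular, $A$ preserves the summands along every essential simple closed curve. We show that $A$ is a scalar.

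\begin{lem}\label{l:four}
Consider a sphere with four holes labelled $1,a,b,c$. Let $\gamma_a$ and $\gamma_b$ be curves which meet twice, and which enclose the first hole together with the hole labelled $a$ and $b$ respectively. Then the matrix relating the bases of $\gamma_a$ and $\gamma_b$ has no zero entry.
\end{lem}

\begin{proof}
The dimension is at most two, and we may assume that it is two. Then both triples $(a\pm1,b,c)$ are admissible. Hence $a+1$, $b+1$, $c+1$ satisfy the strict triangle inequalities, and their sum is less than $2\kappa$.

If an entry were zero, the twists about $\gamma_a$ and $\gamma_b$ would have a common eigenvector. By the lantern relation, it would also be an eigenvector for the twist about the third curve $\gamma_c$ of the lantern. For some choice of signs we would get
\[
\mu_{a\pm1}+\mu_{b\pm1}+\mu_{c\pm1}\equiv\mu_1+\mu_a+\mu_b+\mu_c\pmod{\bZ}.
\]
This says that $\pm(a+1)\pm(b+1)\pm(c+1)\in2\kappa\bZ$, which the inequalities exclude.
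\end{proof}

Take a pair of pants decomposition of $\Sigma-\{p\}$. Its trivalent graph has one leg, labelled $\ell$. Let $\gamma$ be a simple closed curve which meets each pair of pants only in arcs joining different boundary circles. It defines a closed path in the graph without backtracking, so it is essential in $\Sigma$.

Fix a sign for each edge. Starting from an admissible labelling $l$, travel once along the path, and add the sign to the label at each passage through an edge. Each passage through a vertex changes its triple from $(a,b,c)$ to one of the form $(a\pm1,b\pm1,c)$. If all these triples are admissible, we say that the final labelling $l'$ is \emph{linked} to $l$.

\begin{lem}\label{l:link}
The operator $A$ has the same eigenvalue on linked labellings.
\end{lem}

\begin{proof}
Place $\mathbb D$ at the starting point of $\gamma$. Let $O$ be the operator on $Z$ obtained by including $Z$ in $\tilde Z$, pushing $p'$ once around $\gamma$, and projecting to $Z$ along the other summand. The push is supported in an annulus around $\gamma$ containing $\mathbb D$. When $\partial\mathbb D$ is labelled $0$, the space of this annulus is a line for each label of $\gamma$. So $O$ is a scalar on each summand along $\gamma$, and therefore commutes with $A$.

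It suffices to show that the entry of $O$ from $l$ to $l'$ is nonzero. Regard $p'$ and $p''$ as two more legs of the graph, and slide the leg $p'$ along the path. Separating it from $p''$, moving it past a vertex, and finally rejoining it to $p''$ are all changes of basis as in Lemma~\ref{l:four}. Each passage through an edge changes its label by $\pm1$. To arrive at $l'$, all passages through a given edge must have the chosen sign. Hence only one sequence of intermediate labellings contributes. These labellings are admissible, so the entry is a product of nonzero numbers.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem~\ref{t:main}]
Choose the graph as follows. It contains a cycle with two vertices. One of them carries the leg, and the other is joined by a bridge to a graph $G$ of genus $g-1$. If the bridge has label $c$, then $c$ is even and the two edges of the cycle have labels $a$ and $2k-a$, with $|a-k|\leq c/2$.

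Thicken the graph to a surface whose double is $\Sigma$. A labelling defines a system of disjoint strands in the thickening, the number along each edge being its label. Over $G$, the strands form closed curves, together with $c/2$ arcs which end on the bridge. We use three kinds of links.
\begin{enumerate}
\item Following one of the closed curves, with all signs negative, deletes it. Each step removes one strand at a vertex, so the triples stay admissible.
\item Following the cycle, with opposite signs on its two edges, links consecutive allowed values of $a$.
\item If $c\geq2$, use (2) to arrange that $a=k+1$, and close up one of the arcs by going around the cycle. Take the sign $+$ on the edge labelled $k-1$, and $-$ elsewhere. At the end of the bridge, the triple changes from $(k+1,k-1,c)$ to $(k,k,c-2)$. It passes through $(k,k-1,c-1)$ or $(k+1,k,c-1)$, and both are admissible. This deletes the arc.
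\end{enumerate}
These links connect every labelling to the one with $a=k$ and with zero on the bridge and on $G$. By Lemma~\ref{l:link}, $A$ is a scalar.
\end{proof}

\section{Comparison with the Bohr--Sommerfeld formulation}\label{s:BS}

This section explains why the boundary condition of \cite{A} has to be changed. It is not used above. Let $H_P^{(k)}$ be the space of covariant constant sections of $\cL^k$ over the Bohr--Sommerfeld leaves of the Jeffrey--Weitsman polarization \cite{JW} defined by $P$.

In \cite[Definition 1.7 and Theorem 1.8]{A}, these leaves are indexed by the level $k$ labellings of the unmarked surface. For $g=2$ and $k=1$ there are four such labellings. But $M_\sigma$ is then an intersection of two quadrics in $\mathbb P^5$, and $H^{(1)}$ has rank six. So the statement cannot hold as printed.

Correcting the set of leaves is not enough. A limit of parallel transport is equivariant for the Dehn twists about the curves of $P$, and the proof of \cite[Theorem 7.1]{A} uses that it is also projectively compatible with parallel transport. These two properties cannot both hold for an isomorphism.

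\begin{prop}
Let $\gamma\in P$ be non-separating. No family of isomorphisms $H^{(k)}_\sigma\to H_P^{(k)}$, $\sigma\in\cT$, is projectively compatible both with parallel transport and with $\tw_\gamma$.
\end{prop}

\begin{proof}
Such a family would make the actions of $\tw_\gamma$ on $Z$ and on $H^{(k)}_P$ projectively conjugate.

Write the trace of the holonomy around $\gamma$ as $2\cos\pi\phi$, with $\phi\in[0,1]$, and give $M$ the symplectic form prequantized by $\cL^k$. On the connected dense set $0<\phi<1$, the function $\ell\phi$ generates the $2\pi$-periodic twist flow, and $\cL^k$ has holonomy $e^{\pm2\pi i\ell\phi}$ around its orbits \cite{Go,JW}. The Dehn twist rotates these orbits by the angle $\pi\phi$, so it is the time one map of the Hamiltonian $\pi\ell\phi^2/2$. Up to a constant, it therefore acts on $\cL^k$ as parallel transport along the orbits times $e^{\pm\pi i\ell\phi^2/2}$. By continuity, the same descriptions hold along limits of orbits where $\phi\in\{0,1\}$. On a Bohr--Sommerfeld leaf, $a=\ell\phi$ is thus an integer, and $\tw_\gamma$ acts on covariant constant sections by $e^{\pm2\pi ia^2/4\ell}$. Hence $\tw_\gamma^{4\ell}$ is a scalar on $H_P^{(k)}$.

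In $Z$, the labels $0$, $1$ and $2$ all occur on $\gamma$, as one sees by putting a constant label on a cycle of the graph $G$ above. If $\tw_\gamma^{4\ell}$ were a scalar on $Z$, then by (F3) both $3\ell/\kappa$ and $8\ell/\kappa$ would be integers. Then $\ell/(\ell+2)$ would be an integer, which is absurd.
\end{proof}

\end{document}
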